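\documentclass[11pt,letterpaper]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{mydef}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\cores}{\operatorname{cores}}

\begin{document}

\title{Intersections of Quadrics, Pfister Forms, and Stable Irrationality in Superlinear Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A very general complex intersection of $r\geq 3$ quadrics is known to be stably irrational when its dimension $n$ is at most $r+1$. We show that it is not retract rational if $r\geq 4$ and $3\leq n\leq 2r-1$, or if $r$ is large and $3\leq n\leq r^{13/12}$. The first bound completes the solution of the stable rationality problem for very general intersections of quadrics of dimension at most seven. The second shows that no linear lower bound on $n$ in terms of $r$ implies stable rationality. It rests on a polynomial identity which expresses a large subform of a Pfister form through far fewer quadratic equations than it has variables.
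\end{abstract}
\maketitle

\section{Introduction}

Let $X_{n,r}\subset\PP^{n+r}_\CC$ be a very general complete intersection of $r$ quadrics, so that $\dim X_{n,r}=n$. Here \emph{very general} means that the coefficients of the equations are algebraically independent over $\QQ$. When $n\geq r$ this is a Fano variety of index $n-r+1$, and deciding whether it is rational is a classical problem.

Rationality is known when $n$ is quadratic in $r$. If
\begin{equation}\label{rational}
n\geq \binom{r+1}{2}-1,
\end{equation}
then $X_{n,r}$ contains a linear space of dimension $r-1$ \cite{DM}, and projection from it is birational onto $\PP^n$.

Irrationality is known in a much smaller range. Beauville \cite{Bea} proved that $X_{3,3}$ is irrational, and Hassett-Tschinkel \cite{HT} that it is not stably rational. Hassett-Pirutka-Tschinkel \cite{HPT} proved that $X_{4,3}$ is not stably rational. Starting from this example, Nicaise-Ottem \cite{NO} proved stable irrationality for $r\geq3$ and $n\leq r+1$, that is, up to index two. To our knowledge, no case of larger index was known. This leaves two questions, one about the first open cases and one about the size of the threshold.

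\begin{question}\label{q1}
Are the intersections of four quadrics $X_{6,4}\subset\PP^{10}$ and $X_{7,4}\subset\PP^{11}$ stably rational?
\end{question}

\begin{question}\label{q2}
Is there a constant $C$ such that $X_{n,r}$ is stably rational whenever $n\geq Cr$?
\end{question}

We answer both in the negative. The obstruction we use is universal $\CH_0$-triviality, recalled in Section \ref{prelim}.

\begin{thm}\label{A}
If $r\geq4$ and $3\leq n\leq 2r-1$, then $X_{n,r}$ is not universally $\CH_0$-trivial. In particular it is neither stably rational nor retract rational.
\end{thm}

\begin{thm}\label{B}
The same conclusion holds if $r$ is sufficiently large and $3\leq n\leq r^{13/12}$.
\end{thm}

Theorem \ref{A} has the following consequences. The second extends the main result of \cite{HPT}, which concerns fourfolds, to all dimensions $n\geq6$.

\begin{cor}\label{C}
\hfill
\begin{enumerate}
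\item Let $3\leq n\leq7$ or $n=9$. Then $X_{n,r}$ is rational if \eqref{rational} holds, and is not stably rational otherwise.
\item Let $n\geq 6$ and $r=\lfloor n/2\rfloor+1$. The family of smooth $n$-dimensional complete intersections of $r$ quadrics has both rational members and members that are not stably rational.
\end{enumerate}
\end{cor}

We do not determine the exact threshold, which for large $r$ now lies between $r^{13/12}$ and $\binom{r+1}{2}$.

\subsection*{Connection to other work}
We use the specialization method of Voisin \cite{Voi} and Colliot-Th\'el\`ene-Pirutka \cite{CTP}. We apply it to affine families, as Lange-Schreieder \cite{LS} and Lange-Zhang \cite{LZ} do, and detect zero-cycles with a version of Merkurjev's pairing \cite{Mer}. Our special fibres are variants of Schreieder's quadric bundles \cite{Sch}, which build on the examples of Colliot-Th\'el\`ene-Ojanguren \cite{CTO} and of Hassett-Pirutka-Tschinkel. Sections \ref{prelim}--\ref{bundles} put these known ideas in the form we need. The new ingredients are the constructions of Sections \ref{small} and \ref{large}, which obtain such bundles from few quadratic equations.

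Equations of higher degree behave differently. Hotchkiss \cite{Hot} recently proved that very general hypersurfaces of degree at least five are stably irrational in every positive dimension, and B\"ohning-von Bothmer-Pirutka-Zhang \cite{BBPZ} and Liang-Xu \cite{LX} proved this for quartics. By \eqref{rational}, there is no such statement for a fixed number of quadrics.

The grouping of monomials in Section \ref{large} is modelled on a construction of induced matchings due to Alon-Moitra-Sudakov \cite{AMS}. The rank estimate used there is the standard one from the polynomial method in extremal set theory \cite{ABS}.

\section{Zero-Cycles and Symbols}\label{prelim}

\subsection{Universal $\CH_0$-Triviality}
A smooth projective variety $X$ over a field $K$ is \emph{universally $\CH_0$-trivial} if $\deg:\CH_0(X_\Omega)\to\ZZ$ is an isomorphism for every field extension $\Omega/K$. Stably rational and retract rational varieties have this property \cite{CTP}.

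We work over the fields of Puiseux series
$$\kappa=\bigcup_j\CC((t^{1/j})),\qquad K=\bigcup_j\kappa((s^{1/j})).$$
Both are algebraically closed and have the cardinality of $\CC$.

\begin{lem}\label{generic}
Let $q_1,\dots,q_r$ be quadratic forms in $n+r+1$ variables over $\QQ(t,s)$. Let $g_1,\dots,g_r$ be quadratic forms over $\CC$ whose coefficients are algebraically independent over $\QQ$, and let $e\geq1$. Then
$$X=\{q_1+s^eg_1=\dots=q_r+s^eg_r=0\}\subset\PP^{n+r}_K$$
is a smooth complete intersection, and it is universally $\CH_0$-trivial if and only if $X_{n,r}$ is.
\end{lem}

\begin{proof}
Since $t,s$ are algebraically independent over $\CC$, the coefficients of the $g_i$ are algebraically independent over $\QQ(t,s)$. Hence so are those of the $q_i+s^eg_i$. There is therefore an isomorphism of fields $K\cong\CC$ taking the equations of $X$ to those of $X_{n,r}$.
\end{proof}

\subsection{Symbols and Pfister Forms}
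For a field $E$ containing $\CC$, write $H^m(E)=H^m(E,\ZZ/2)$ for Galois cohomology. Elements $x_1,\dots,x_m\in E^\times$ define a symbol $(x_1,\dots,x_m)\in H^m(E)$. We say that Laurent monomials in $x_1,\dots,x_m$ have \emph{distinct parities} if their exponent vectors are pairwise distinct modulo $2$. We need two standard facts.

\begin{lem}[Elman-Lam \cite{EL}]\label{pfister}
Let $c_1,\dots,c_k$ be Laurent monomials in $x_1,\dots,x_m\in E^\times$ with distinct parities. If $\sum_i c_iY_i^2$ has a nontrivial zero over $E$, then $(x_1,\dots,x_m)=0$ in $H^m(E)$.
\end{lem}

Indeed, this form is a subform of the Pfister form $\bigotimes_j\langle1,x_j\rangle\cong\bigotimes_j\langle1,-x_j\rangle$, and the symbol of an isotropic Pfister form vanishes.

\begin{lem}[Reciprocity, {\cite[\S2]{Ros}}]\label{recip}
Let $C$ be a regular projective integral curve over a field $L\supset\CC$, and let $\beta\in H^{m+1}(L(C))$. Then
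$$\sum_{p\in C}\cores_{L(p)/L}\,\partial_p\beta=0\quad\text{in } H^m(L),$$
where $\partial_p$ is the residue at the closed point $p$.
\end{lem}

The residue $\partial_p$ factors through the cohomology of the completion of $L(C)$ at $p$.

\section{The Specialization Criterion}

In what follows, a \emph{valued field} is a field $E\supset\kappa$ that is complete for a discrete valuation $v$ which is trivial on $\kappa$. Its ring of integers is $\mathcal O_E$. By Hensel's lemma, $1+a$ is a nonzero square in $E$ whenever $v(a)>0$.

Let $Z$ be an affine $\kappa$-scheme of finite type, and let $x_1,\dots,x_m$ be units on $Z$. For a point $P$ of $Z$ with values in a field, put $\alpha(P)=(x_1(P),\dots,x_m(P))$.

\begin{mydef}
We say that $\alpha$ \emph{vanishes at infinity} if $\alpha(P)=0$ for every valued field $E$ and every $P\in Z(E)\setminus Z(\mathcal O_E)$.
\end{mydef}

\begin{lem}\label{pairing}
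Suppose that $\alpha$ vanishes at infinity, and let $L/\kappa$ be a field extension. The map $P\mapsto\cores_{L(P)/L}\alpha(P)$ on closed points induces a homomorphism $\CH_0(Z_L)\to H^m(L)$.
\end{lem}

\begin{proof}
Let $D\subset Z_L$ be a closed integral curve and let $\varphi\in L(D)^\times$. Let $C$ be the regular projective model of $D$, which contains the normalization $\widetilde D$ as an open subset. We apply Lemma \ref{recip} to $\beta=(\varphi,x_1,\dots,x_m)$.

If $p\notin\widetilde D$, the generic point of $D$ gives a non-integral point of $Z$ over the completion of $L(C)$ at $p$. So $\beta$ vanishes over that completion, and $\partial_p\beta=0$. If $p\in\widetilde D$ lies over $P\in D$, the $x_j$ are units at $p$, and
$$\cores_{L(p)/L}\partial_p\beta=\operatorname{ord}_p(\varphi)\,[L(p):L(P)]\,\cores_{L(P)/L}\alpha(P).$$
The sum of these terms is the value of our map on $\operatorname{div}(\varphi)$, which is therefore zero.
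\end{proof}

\begin{prop}\label{criterion}
Let $\mathcal U$ be an affine open subscheme of $\Aff^N_{\kappa[[s]]}$, and let $\mathcal X\subset\mathcal U$ be defined by equations $f_1,\dots,f_r$. Let $Z$ be the special fibre of $\mathcal X$, with units $x_1,\dots,x_m$. Assume the following.
\begin{enumerate}
\item $\mathcal X_K$ is isomorphic to an open subscheme of a smooth projective $K$-variety $X$ of positive dimension.
\item $\alpha$ vanishes at infinity on $Z$.
\item There are a field $L\supset\kappa$ and a point $P_0\in Z(L)$ with $\alpha(P_0)\neq0$, at which the differentials of the $f_i \bmod s$ are linearly independent.
\end{enumerate}
Then $X$ is not universally $\CH_0$-trivial.
\end{prop}

\begin{proof}
By (3) and Hensel's lemma, $P_0$ lifts to a point $P\in\mathcal X(L[[s]])$. Let $\Omega=\bigcup_jL((s^{1/j}))$, which contains $K$. Since $\mathcal X_K$ is affine, $X$ has a $K$-point $P'$ outside $\mathcal X_K$.

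Suppose that $X$ is universally $\CH_0$-trivial. Then $[P]=[P']$ in $\CH_0(X_\Omega)$, so $[P]=0$ in $\CH_0(\mathcal X_\Omega)$. This relation already holds over $L((s^{1/j}))$ for some $j$. The specialization homomorphism \cite[\S20.3]{Ful} over $L[[s^{1/j}]]$ then gives $[P_0]=0$ in $\CH_0(Z_L)$. By Lemma \ref{pairing}, this forces $\alpha(P_0)=0$, a contradiction.
\end{proof}

\section{Affine Quadric Bundles over a Torus}\label{bundles}

Let $c,c_1,\dots,c_k,d_1,d_2,\dots$ be finitely many Laurent monomials in $x_1,\dots,x_m$ with distinct parities, and let $h_l\in\QQ[x_1,\dots,x_m]$. Our special fibres will all be of the form $Z=\{F=0\}\subset(\Aff^1\setminus0)^m\times\Aff^{k+1}$, over $\kappa$, where
\begin{equation}\label{F}
F=c\,y_0^2+\sum_{i=1}^kc_i\,y_i^2+t\sum_ld_l\,h_l^2-c.
\end{equation}

\begin{lem}\label{point}
There are a field $L\supset\kappa$ and a point $P_0\in Z(L)$ such that $\alpha(P_0)\neq0$ and $\frac{\partial F}{\partial y_0}(P_0)\neq0$.
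\end{lem}

\begin{proof}
Let $L_0=\CC(x_1,\dots,x_m)$ and $L=\bigcup_jL_0((t^{1/j}))$. Take the point with the tautological coordinates $x_j$, with $y_i=0$ for $i\geq1$, and with
$$y_0=\Big(1-\frac tc\sum_ld_lh_l^2\Big)^{1/2}\in L_0[[t]]^\times.$$
The derivative $2cy_0$ is nonzero. The symbol is nonzero in $H^m(L_0)$, as one sees by taking successive residues along the $x_j$. Each map $H^m(L_0)\to H^m(L_0((t^{1/j})))$ is injective, so the symbol is nonzero in $H^m(L)$.
\end{proof}

\begin{lem}\label{dominate}
Let $E$ be a valued field and $P\in Z(E)$. If at $P$ one of the terms $cy_0^2$, $c_iy_i^2$, $td_lh_l^2$ has valuation less than $v(c)$, then $\alpha(P)=0$.

Consequently, to show that $\alpha$ vanishes at infinity it suffices to treat the points at which some $v(x_j)$ is nonzero.
\end{lem}

\begin{proof}
Let $M$ be such a term. Then $M-c=M(1-c/M)$ is the product of $M\neq0$ and a nonzero square. As $t$ is a square in $\kappa$, the equation $F(P)=0$ exhibits a nontrivial zero of the diagonal form with coefficients $c,c_i,d_l$. Lemma \ref{pfister} gives $\alpha(P)=0$.

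If all $x_j$ are units and $P$ is not integral, then $v(y_i)<0$ for some $i\geq0$, and the first statement applies.
\end{proof}

\subsection{Proof Strategy}
The dimension of $Z$ is $m+k$. We want $Z$ to be the special fibre of a family cut out by $r$ quadrics, with $m+k$ as large as possible compared to $r$.

For Theorem \ref{A} we take $m=r-1$ and identify the torus with an open subset of the linear system spanned by the quadrics. For Theorem \ref{B} we take $m$ logarithmic in $r$, and use the quadrics to compute $F$ step by step. Computing the terms $c_iy_i^2$ separately would take at least $k$ equations. We show that for suitable $c_i$ their sum can be computed with fewer than $k^{12/13}$.

\section{Dimension at Most $2r-1$}\label{small}

Fix $r\geq4$ and $0\leq k\leq r$. In this section the torus has coordinates $x_2,\dots,x_r$, the symbol is $\alpha=(x_2,\dots,x_r)$, and we put $x_1=1$.

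\subsection{The Special Fibre}
For $4\leq j\leq r$ let $h_j=x_1+x_2+x_3+x_j$, and define
\begin{equation}\label{FA}
F=x_2x_3\,y_0^2+\sum_{i=1}^kx_i\,y_i^2+t\Big(x_3x_4+x_2x_3x_4+\sum_{j=4}^r\frac{x_2}{x_j}h_j^2\Big)-x_2x_3.
\end{equation}
The monomials $x_2x_3$, $x_i$, $x_3x_4$, $x_2x_3x_4$, $x_2/x_j$ have distinct parities, so $F$ has the form \eqref{F}.

\begin{lem}\label{infA}
The symbol $\alpha$ vanishes at infinity on $Z=\{F=0\}$.
\end{lem}

\begin{proof}
Let $P\in Z(E)$ and write $v_i=v(x_i)$, so that $v_1=0$. By Lemma \ref{dominate} we may assume that the $v_i$ are not all equal. Put $\mu_j=\min(v_1,v_2,v_3,v_j)$ for $j\geq4$.

Suppose first that $v(h_j)>\mu_j$ for some $j$. Choose $a\in\{1,2,3,j\}$ with $v_a=\mu_j$. Then $x_a-h_j$ is the product of $x_a$ and a nonzero square. The identity $x_1+x_2+x_3+x_j-h_j=0$ thus shows that $\langle x_1,x_2,x_3,x_j\rangle$ is isotropic, and $\alpha(P)=0$ by Lemma \ref{pfister}.

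We may now assume that $v(h_j)=\mu_j$ for all $j$. Then
$$v\Big(\frac{x_2}{x_j}h_j^2\Big)-v(x_2x_3)=2\mu_j-v_j-v_3\leq0.$$
If this is negative for some $j$, Lemma \ref{dominate} applies. Otherwise $v_3=v_4=\dots=v_r\leq\min(v_1,v_2)$. Since the $v_i$ are not all equal, either $v_4<v_2$ or $v_4<v_1=0$. In the first case $v(x_3x_4)<v(x_2x_3)$, and in the second $v(x_2x_3x_4)<v(x_2x_3)$. Lemma \ref{dominate} applies in both.
\end{proof}

\subsection{The Quadrics}
Consider the projective space of dimension $N=2r+k-1$ with coordinates
$$z_1,z_2,\quad w_2,w_3,\quad z_4,\dots,z_r,\quad u_2,\dots,u_r,\quad y_1,\dots,y_k.$$
We define quadratic forms $q_1,\dots,q_r$ over $\QQ(t,s)$ as the coefficients of indeterminates $\lambda_1,\dots,\lambda_r$ in
\begin{equation}\label{quadrics}
\begin{aligned}
\sum_{i=1}^r\lambda_iq_i={}&u_2(\lambda_2z_1-\lambda_1z_2)+u_3(\lambda_3w_2-\lambda_2w_3)+\sum_{j=4}^ru_j(\lambda_jz_j-\lambda_1z_2)\\
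&+s^{-2}(w_2-z_2)(\lambda_1w_3-\lambda_3z_1)+\sum_{i=1}^k\lambda_iy_i^2+tB-\lambda_3z_1z_2,
\end{aligned}
\end{equation}
where
$$B=\lambda_4(z_1+z_2)w_3+\sum_{j=4}^r\Big((\lambda_1+\lambda_2+\lambda_3+2\lambda_j)(z_1+z_2+w_3)z_j+\lambda_jz_1z_2\Big).$$

\begin{proof}[Proof of Theorem \ref{A}]
First let $r-1\leq n\leq2r-1$, and take $k=n-r+1$, so that $N=n+r$. Let $X\subset\PP^N_K$ be defined by the forms $\tilde q_i=q_i+s^5g_i$, with $g_i$ as in Lemma \ref{generic}.

On the chart $z_1=1$ make the substitution
\begin{equation}\label{subst}
z_2=x_2,\qquad w_2=x_2(1+sy_0),\qquad w_3=x_3(1+sy_0),\qquad z_j=\frac{x_2}{x_j}\ \ (j\geq4),\qquad u_i=s^{-2}u_i'.
\end{equation}
Over $K$, this identifies the open set where $z_2,w_2,w_3,z_4,\dots,z_r$ are nonzero with $\mathcal U_K$, where
$$\mathcal U=\operatorname{Spec}\kappa[[s]]\big[x_2^{\pm1},\dots,x_r^{\pm1},\,y_0,\dots,y_k,\,(1+sy_0)^{-1},\,u_2',\dots,u_r'\big].$$
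Since $x_1=1$, the variety $X$ is cut out on this open set by
$$f_1=\sum_{i=1}^rx_i\tilde q_i,\qquad f_i=s^2\tilde q_i\quad(2\leq i\leq r).$$

We check that the $f_i$ are regular on $\mathcal U$ and compute them modulo $s$. After the substitution, each $g_i$ has a pole of order at most four in $s$, so $s^5g_i$ is regular and divisible by $s$.

To find $f_1$, set $\lambda_i=x_i$ in \eqref{quadrics}. The terms containing the $u_i$ vanish identically. The next term is $s^{-2}(sx_2y_0)(sx_3y_0)=x_2x_3y_0^2$, and the last is $-x_2x_3$. Writing $\sigma=x_1+x_2+x_3$, we have
$$B\equiv x_3x_4(1+x_2)+\sum_{j=4}^r\frac{x_2}{x_j}\big((\sigma+2x_j)\sigma+x_j^2\big)\pmod s.$$
Since $(\sigma+2x_j)\sigma+x_j^2=h_j^2$, we obtain $f_1\equiv F \pmod s$, with $F$ as in \eqref{FA}. For the other equations, note that $w_2-z_2$ is divisible by $s$. Hence
$$f_2\equiv u_2'-x_3u_3',\qquad f_3\equiv x_2u_3',\qquad f_j\equiv\frac{x_2}{x_j}u_j'\quad(j\geq4)\pmod s.$$

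The special fibre of $\mathcal X=\{f_1=\dots=f_r=0\}$ is therefore $\{u_2'=\dots=u_r'=F=0\}\cong Z$. Conditions (2) and (3) of Proposition \ref{criterion} follow from Lemmas \ref{infA} and \ref{point}. So $X$ is not universally $\CH_0$-trivial, and by Lemma \ref{generic} neither is $X_{n,r}$.

If $3\leq n<r-1$, carry out the construction with $n+1\geq4$ in place of $r$ and with $k=0$. Then add $r-n-1$ new coordinates $\zeta_l$, with the equations $z_1\zeta_l+s^5g_l'$. Here all the perturbing forms $g_i,g_l'$ are taken in the enlarged set of variables, with algebraically independent coefficients. The new equations reduce to $\zeta_l=0$ modulo $s$, so the special fibre is again $Z$, and the same argument applies.
\end{proof}

\section{Superlinear Dimension}\label{large}

\subsection{Quadratic Programs}
\begin{mydef}
A \emph{quadratic program} of length $r$ in variables $x,y$ is a sequence of polynomials $G_j(x,y,w_1,\dots,w_{j-1})$, $1\leq j\leq r$, of degree at most two over $\QQ(t)$. It \emph{computes} the polynomial in $x,y$ obtained from $G_r$ by the successive substitutions $w_j=G_j$.
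\end{mydef}

A single step may involve any number of variables. A program can always be lengthened by inserting steps $G_j=0$.

\begin{prop}\label{program}
Let $F$ be a polynomial of the form \eqref{F}, such that $\alpha$ vanishes at infinity on $Z=\{F=0\}$. If $F$ is computed by a quadratic program of length $r$, then $X_{m+k,r}$ is not universally $\CH_0$-trivial.
\end{prop}

\begin{proof}
Consider the affine space of dimension $m+k+r$ with coordinates $x_1,\dots,x_m$, $y_0,\dots,y_k$, $w_1,\dots,w_{r-1}$. Let $\mathcal U$ be the open subscheme where $x_1\cdots x_m$ is invertible. Put
$$f_j=w_j-G_j+sg_j\quad(j<r),\qquad f_r=G_r+sg_r,$$
where the $g_j$ are dehomogenizations of forms as in Lemma \ref{generic}. Modulo $s$, the first $r-1$ equations define the graph of a polynomial map, so the special fibre is isomorphic to $Z$. At the point of Lemma \ref{point}, the differentials of the $f_j \bmod s$ are independent. The result follows from Proposition \ref{criterion} and Lemma \ref{generic}.
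\end{proof}

\subsection{A Low Rank Identity}
We start from the identity
$$x_1\,y^2+x_2x_3\,y'^2=(y+x_2x_3\,y')(x_1\,y+y')-(1+x_1x_2x_3)\,yy'.$$
It replaces two squares by one product, and the coefficient of the error term is the same for all three ways of splitting $\{1,2,3\}$ into a point and a pair. We apply it in many triples of variables at once.

Fix $h\geq1$ and take $m=48h$ variables $x_{e,i}$, where $1\leq e\leq16h$ and $1\leq i\leq3$. A \emph{word} is a sequence $T=(T_e)_{e=1}^{16h}$ of subsets of $\{1,2,3\}$. It determines squarefree monomials
$$a_T=\prod_{|T_e|\geq2}\ \prod_{i\in T_e}x_{e,i},\qquad b_T=\prod_{|T_e|\leq1}\ \prod_{i\in T_e}x_{e,i},\qquad x^T=a_Tb_T.$$
Call an entry $T_e$ \emph{mixed} if it has one or two elements. We define two sets of words:
\begin{itemize}
\item $I$ consists of the words with exactly $4h$ entries of size one and exactly $4h$ entries of size two.
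\item $S$ consists of the words with at most $6h$ mixed entries.
\end{itemize}

Write $T\sim T'$ if $T,T'\in I$ and $T'$ is obtained from $T$ by replacing some mixed entries by their complements. An equivalence class is given by the $8h$ mixed positions, an unordered pair of complementary mixed subsets at each of them, and the remaining $8h$ entries. The number of classes is thus
$$g=\binom{16h}{8h}3^{8h}\,2^{8h}.$$
Within its class, $T$ is determined by the set $J(T)=\{e:|T_e|=1\}$, which can be any $4h$ of the $8h$ mixed positions.

\begin{lem}\label{identity}
Let $\rho=g\sum_{j<h}\binom{8h}{j}$. There is an identity over $\QQ$ of the form
\begin{equation}\label{key}
\sum_{T\in I}x^Ty_T^2=\sum_{\nu=1}^{\rho}\ell_\nu\,\ell_\nu'+\sum_{U\in S}x^Uq_U(y),
\end{equation}
where each $\ell_\nu$ is a linear combination of the $a_Ty_T$, each $\ell_\nu'$ is a linear combination of the $b_Ty_T$, and each $q_U$ is a quadratic form in the $y_T$ with constant coefficients.
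\end{lem}

\begin{proof}
For $T\sim T'$ put $\delta(T,T')=4h-|J(T)\cap J(T')|$. The two words differ in exactly $2\delta(T,T')$ positions. Let $p(u)=\prod_{j=1}^{h-1}(1-u/j)$, and consider
$$R=\sum_{T\sim T'}p\big(\delta(T,T')\big)\,(a_Ty_T)(b_{T'}y_{T'}),$$
where the sum is over ordered pairs.

Fix an equivalence class. For each $T'$ in it, $p(\delta(T,T'))$ is a polynomial of degree less than $h$ in the indicator vector of $J(T)$, which lies in $\{0,1\}^{8h}$. Such functions are spanned by the squarefree monomials of degree less than $h$. So the matrix $\big(p(\delta(T,T'))\big)$ has rank at most $\sum_{j<h}\binom{8h}{j}$ on this class. Writing it as a sum of matrices of rank at most one, and summing over the classes, we get $R=\sum_{\nu=1}^\rho\ell_\nu\ell_\nu'$.

Since $p(0)=1$, the terms of $R$ with $T=T'$ add up to the left side of \eqref{key}. A nonzero term with $T\neq T'$ has $\delta(T,T')\geq h$, so $T$ and $T'$ differ in at least $2h$ of their $8h$ mixed positions. At such a position $e$, the factor of $a_Tb_{T'}$ is $1$ if $|T_e|=1$, and is $x_{e,1}x_{e,2}x_{e,3}$ if $|T_e|=2$. At every other position it is $\prod_{i\in T_e}x_{e,i}$. Hence $a_Tb_{T'}=x^U$ for a word $U$ with at most $6h$ mixed entries. Collecting these terms according to $U$ gives \eqref{key}.
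\end{proof}

\subsection{Size Bounds}
Using $\binom{2a}{a}\geq4^a/(2a+1)$, we have
$$|I|=g\binom{8h}{4h}\geq\frac{(2^{32}\,3^8)^h}{(16h+1)(8h+1)}.$$
Next, $\sum_{j\leq h}\binom{8h}{j}\leq7^h(1+\tfrac17)^{8h}$ and $g\leq(2^{24}3^8)^h$, so
$$\rho\leq\Big(\frac{2^{48}\,3^8}{7^7}\Big)^h.$$
In the same way,
$$|S|=\sum_{j\leq6h}\binom{16h}{j}6^j\,2^{16h-j}\leq5^{6h}\Big(2+\frac65\Big)^{16h}=\Big(\frac{2^{64}}{5^{10}}\Big)^h.$$
Finally, there are at most $5^{16h}$ distinct monomials $a_T$, and at most $4^{16h}$ distinct monomials $b_T$. Numerically,
\begin{equation}\label{numbers}
2^{32}\,3^8>2^{44.67},\qquad\frac{2^{48}\,3^8}{7^7}<2^{41.03},\qquad\frac{2^{64}}{5^{10}}<2^{40.79},\qquad5^{16}<2^{37.16}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{B}]
Renumber the variables $x_{e,i}$ as $x_1,\dots,x_m$, and put $c=x_1\cdots x_m$. For a subset $I'\subset I$, define
$$F=c\,y_0^2+\sum_{T\in I'}x^Ty_T^2+t\Big(1+\sum_{j=1}^mx_j^{m+1}\Big)-c.$$
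The exponent $m+1$ is odd, and the $x^T$ are distinct squarefree monomials of degree between $12h$ and $36h$. So the monomials $c$, $x^T$, $1$, $x_j^{m+1}$ have distinct parities, and $F$ has the form \eqref{F}, with all $h_l=1$.

We check that $\alpha$ vanishes at infinity. Consider a point over a valued field at which some $v(x_j)$ is nonzero, and let $\mu=\min_jv(x_j)$. If $\mu\geq0$, then $v(1)=0<v(c)$. If $\mu=v(x_j)<0$, then $v(x_j^{m+1})=(m+1)\mu<m\mu\leq v(c)$. Lemma \ref{dominate} applies in both cases.

Set $y_T=0$ in \eqref{key} for $T\notin I'$. The following quadratic program then computes $F$.
\begin{enumerate}
\item Compute all the monomials $a_T$, $b_T$, $x^U$ for $U\in S$, $c$, and $x_j^{m+1}$. Each distinct monomial takes at most $m$ steps.
\item Compute each $\ell_\nu$, each $\ell_\nu'$, each $q_U(y)$, and $y_0^2$. Each takes one step, being quadratic in the $y$'s and the results of (1).
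\item Compute $F$. By \eqref{key} it is quadratic in the previous results, so this takes one step.
\end{enumerate}
The length of this program is at most
$$m\big(5^{16h}+4^{16h}+|S|+m+1\big)+2\rho+|S|+2.$$
By \eqref{numbers}, for large $h$ this is at most $2^{41.1h}$, while $|I|\geq2^{44.6h}$.

Given a large $r$, take $h=\lfloor(\log_2r)/41.1\rfloor$. Then for every $I'$, the polynomial $F$ is computed by a program of length $r$. By Proposition \ref{program}, $X_{n,r}$ is not universally $\CH_0$-trivial for $m\leq n\leq m+|I|$. Since $44.6/41.1>13/12$, for large $r$ we have
$$|I|\geq2^{-44.6}\,r^{44.6/41.1}\geq r^{13/12}.$$
The remaining values $3\leq n<m=48h$ are at most $2r-1$, so they are covered by Theorem \ref{A}.
\end{proof}

\section{Rational Members}

Let $\Lambda\subset\PP^{n+r}$ be a linear space of dimension $r-1$. Choose coordinates $u_1,\dots,u_r,z_0,\dots,z_n$ in which $\Lambda=\{z=0\}$. An intersection $X$ of $r$ quadrics containing $\Lambda$ has equations
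$$\sum_{a=1}^ru_a\,\ell_{ia}(z)+p_i(z)=0,\qquad1\leq i\leq r,$$
with $\ell_{ia}$ linear and $p_i$ quadratic. For general such equations $\det(\ell_{ia})\neq0$, so one can solve for the $u_a$ as rational functions of $z$. This is the projection mentioned in the introduction.

\begin{proof}[Proof of Corollary \ref{C}]
For (1), the case where \eqref{rational} holds was recalled in the introduction. If \eqref{rational} fails, then either $r=3$ and $n\in\{3,4\}$, or $r=4$ and $n\leq7$, or $r\geq5$ and $n\leq9$. The first case is covered by \cite{HT} and \cite{HPT}, and the other two by Theorem \ref{A}.

For (2), we have $r\geq4$ and $2r-2\leq n\leq2r-1$. The very general member is not stably rational by Theorem \ref{A}. Let $X$ be a general member containing $\Lambda$. By Bertini's theorem, it is smooth of dimension $n$ away from $\Lambda$. Along $\Lambda$, its Jacobian is a general $r\times(n+1)$ matrix of linear forms in $u$. Such a matrix drops rank in codimension $n-r+2\geq r>\dim\Lambda$, hence nowhere on $\Lambda$. So $X$ is a smooth complete intersection, and it is rational by projection from $\Lambda$.
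\end{proof}

\begin{remark}
The exponent $13/12$ is not optimized, and by \eqref{rational} no exponent above $2$ is possible. We do not know whether $X_{n,r}$ is stably irrational in all cases with $n\geq3$ where \eqref{rational} fails. The first undecided case is the intersection of four quadrics in $\PP^{12}$.
\end{remark}

\end{document}
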